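# Closed $G_2$-structures exist stably, and every asymptotically conical shrinker models a singularity of compact Laplacian flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every closed spin 7-manifold carries a closed $G_2$-structure after connected sum with sufficiently many copies of one fixed $S^3$-bundle over $S^4$. The cohomology class on the original manifold is arbitrary, and the structure can be prescribed on a compact domain. Using this, we show that every non-flat asymptotically conical Laplacian shrinker is the blow-up of a Laplacian flow on a closed manifold. In particular, Laplacian flow on closed manifolds can become singular in finite time.

## 1. Introduction

Bryant's Laplacian flow $\partial_t\varphi=\Delta_\varphi\varphi$ is meant to deform closed $G_2$-structures to torsion-free ones [Br]. Two questions underlie this programme. Which closed manifolds carry closed $G_2$-structures? Which finite-time singularities does the flow form on them?

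**Previous results.** A 7-manifold has a $G_2$-structure if and only if it is orientable and spin. Closed $G_2$-structures satisfy an h-principle on open manifolds [EM], and coclosed ones do so on all manifolds [CN1]. On closed manifolds, closed $G_2$-structures have come only from special constructions, such as holonomy-$G_2$ gluing, locally homogeneous spaces and orbifold resolution [J, FFKM, MM]. It was open whether a simply connected closed manifold can carry a closed $G_2$-structure but no torsion-free one [MM].

For the flow, short-time existence and a curvature blow-up criterion are known [BX, LW]. Haskins–Nordström [HN] found asymptotically conical (AC) shrinkers on $\Lambda^2_-S^4$ and $\Lambda^2_-\mathbb{CP}^2$. Haskins–Khan–Payne [HKP] proved that an AC gradient shrinker end is determined by its cone. They raised the problem of which shrinker geometries model singularities on compact manifolds. To my knowledge, no finite-time singularity of the flow on a closed manifold was known.

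**New results.** Let $E$ be the unit sphere bundle of $\Lambda^2_-S^4\oplus\mathbb R$.

**Theorem A.** *Let $M$ be a closed connected oriented spin 7-manifold.*

1. *For every $a\in H^3(M;\mathbb R)$ and all sufficiently large $k$, the manifold $M\#kE$ has a closed $G_2$-structure whose class has $H^3(M)$-component $a$.*
2. *Let $\varphi$ be a closed $G_2$-structure on a compact smooth domain $Z\subsetneq M$. Suppose $\varphi$ extends to $M$ as a positive form and, separately, as a closed form. Then $\varphi$ extends to a closed $G_2$-structure on $M\#kE$ for some $k$, with the sums formed outside $Z$.*

**Corollary B.**

1. *Every finitely presented group is the fundamental group of a closed manifold with a closed $G_2$-structure.*
2. *For large $k$, the simply connected manifold $(S^2\times S^5)\#kE$ has a closed $G_2$-structure but no torsion-free one.*
3. *Every compact connected manifold with boundary carrying a closed $G_2$-structure embeds, with its structure, in a closed manifold with a closed $G_2$-structure.*

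An *AC shrinker* is a connected manifold $X$ with a closed $G_2$-structure $\varphi_X$ and a vector field $V$ satisfying
$$\Delta\varphi_X=-\tfrac32\varphi_X+\mathcal L_V\varphi_X,$$
with the following behaviour at infinity. Outside a compact set, $X=(r_0,\infty)\times\Sigma$ with $\Sigma$ closed, $V=\frac12r\partial_r$, and $|\nabla^j(\varphi_X-\varphi_C)|=O(r^{-2-j})$ for all $j$. Here $\varphi_C$ is a closed $G_2$-structure homogeneous of degree 3. Complete gradient shrinkers with conical ends are put in this form in [HKP, §4]. For the examples of [HN] it also follows from their explicit formulas. We do not assume that $V$ is a gradient.

**Theorem C.** *Let $(X,\varphi_X,V)$ be a non-flat AC shrinker. There is a Laplacian flow $\varphi(t)$, $-T\le t<0$, of closed $G_2$-structures on a closed 7-manifold with*
$$c|t|^{-1}\le\max|\mathrm{Rm}|\le C|t|^{-1},\qquad c>0 .$$
*Modulo diffeomorphisms, $|t|^{-3/2}\varphi(t)\to\varphi_X$ in $C^\infty_{\rm loc}(X)$ as $t\to0$. Also modulo diffeomorphisms, $\varphi(t)$ converges smoothly away from the collapsing core of $X$ to a closed $G_2$-structure with a conical singularity $\varphi_C+O(r^\delta)$, $\delta>0$.*

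Theorem A does not decide whether $S^7$ has a closed $G_2$-structure, since our forms have nonzero periods on the added summands. Theorem C makes no claim about stability of the singularity.

**Method.** A closed $G_2$-structure on $N^6\times[0,1]$ is a path of closed 3-forms with $\dot\rho=d\omega$, where $\omega$ must lie in a convex cone [D]. This one-sidedness prevents the use of convex integration. In §3 we build an explicit $SO(4)$-invariant plug which, at the cost of adding $E\#E$, allows a step in the forbidden direction. In §§4–5 we use many small plugs to reverse arbitrary paths. The statement is analogous to Taubes's stabilisation theorem for anti-self-dual metrics [T]. Reducing existence to one local filling problem follows the philosophy of [BEM].

Theorem C is the analogue of theorems of Stolarski [S] for Ricci flow and Lee–Zhao [LZ] for mean curvature flow. There a truncated shrinker is easily closed up, whereas here that step is Corollary B(3). The analysis in §6 is independent of those papers and uses no self-adjointness.

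## 2. Preliminaries

On $\mathbb R^7=\operatorname{Im}\mathbb H\oplus\mathbb H$, with coordinates $(b,x)$, put
$$\varphi_\flat=db_{123}-\sum_i db_i\wedge\omega_i,\qquad \omega_i=dx_0\wedge dx_i+dx_j\wedge dx_k\quad(ijk\text{ cyclic}).$$
A 3-form in dimension 7 is *definite* if it is linearly equivalent to $\varphi_\flat$. It is *positive* if it also induces the given orientation. The form $\varphi_\flat+\lambda\,db_{123}$ is positive for all $\lambda>-1$.

In dimension 6, a 3-form $\rho$ is *definite* if it is equivalent to $\operatorname{Re}(dz_1\wedge dz_2\wedge dz_3)$. Together with an orientation it determines a complex structure. The form $\rho+dt\wedge\omega$ is positive exactly when $\rho$ is definite and $\omega$ tames this complex structure [D, §2.1]. This condition is convex in $\omega$.

We use three known theorems.

* **(H1)** (Gromov; [EM, §10.2].) On an open 7-manifold, every positive 3-form is homotopic through positive forms to a closed one in any prescribed cohomology class.
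* **(H2)** ([D, §4], [Ma].) On a closed oriented 6-manifold, suppose two cohomologous closed definite 3-forms are homotopic through definite forms. Then they are joined by a path of closed definite forms in the same class.
* **(H3)** (Wilkens; see [CN2].) Closed 2-connected 7-manifolds with torsion-free $H^4$, in which $p_1/2$ has divisibility exactly 2, are classified up to oriented diffeomorphism by $b_3$.

The next lemma is a relative form of [D, Proposition 2].

**Lemma 1.** *Let $\varphi_\pm$ be closed positive forms on the two closed sides of a hypersurface $N$, with the same pullback $\rho$ to $N$. Suppose they join smoothly away from a compact subset of $N$. Then a change in an arbitrarily small neighbourhood of that subset produces a smooth closed positive form.*

*Proof.* Integrate in a collar coordinate $t$ and use a cutoff on $N$. This writes the piecewise form as $\rho+d(\beta+t_+\nu)$, where $t_+=\max(t,0)$, the forms $\beta,\nu$ are smooth, and $\nu$ is supported near the compact subset. Replace $t_+$ by a smooth convex function equal to it for $|t|\ge\varepsilon$. Where the form changes, it is within $O(\varepsilon)$ of a convex combination of the two one-sided values along $N$. These combinations are positive. ∎

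## 3. The plug

Put $P=E\#E$. Let $\sigma$ be the pullback of the area form of $S^2$ by $b/|b|$.

**Proposition 2.** *Let $K\ge0$, and let $\chi:\mathbb R^4\to[0,1]$ be smooth and supported in $\{|x|<1\}$. For all large $R$, there is a closed $G_2$-structure on $\mathbb R^7\#P$ which equals*
$$\varphi_\flat-K\,d\big(\chi(x/R)\,\sigma\big)$$
*outside $D=\{|b|\le3,\ |x|\le3R\}$. The sum is formed inside $D$.*

### 3.1 Invariant forms

Let $Y=(Sp(1)\times Sp(1))/U(1)$, where $e^{i\alpha}$ acts diagonally on the right. Write $q_1^{-1}dq_1=e_1i+e_2j+e_3k$, and define $e_i'$ likewise from $q_2$. Then $de_1=-2e_2\wedge e_3$ and cyclically. The following forms descend to $Y$:
$$\theta=e_1-e_1',\quad p=e_2\wedge e_3,\quad p'=e_2'\wedge e_3',\quad \kappa=p+p',\quad o=p-p',$$
$$m=e_2\wedge e_3'+e_2'\wedge e_3,\qquad n=e_2\wedge e_2'+e_3\wedge e_3'.$$
They satisfy $dp=dp'=0$, $d\theta=-2o$ and $dm=2\theta\wedge n$.

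For functions $f,g$ of $(y,s)\in(0,\infty)\times\mathbb R$, set
$$\varphi(f,g)=d\big(y\,m-f\kappa-\tfrac12g\,ds\wedge\theta\big).$$
Call $(f,g)$ *admissible* if
$$g>0,\qquad g_y>0,\qquad f_y^2+f_s^2/g^2<1. \tag{1}$$
In terms of $F=y-f$, the last inequality reads
$$F_s^2<g^2F_y(2-F_y). \tag{2}$$

**Lemma 3.** *Admissible pairs give definite forms, all inducing the same orientation.*

*Proof.* In the coframe $(e_2,e_3',e_2',e_3)$, the forms $m,n,o$ are the standard triple $\omega_1,\omega_2,\omega_3$, and $\kappa$ is anti-self-dual of the same length. With $(B_1,B_2,B_3)=(-dy,-2y\theta,g\,ds)$ we have
$$\varphi(f,g)=\frac{g_y}{4yg}B_{123}-B_1\wedge(m-f_y\kappa)-B_2\wedge n-B_3\wedge\Big(o+\frac{f_s}g\kappa\Big).$$
Fix a point and scale $df$ continuously from $0$ to its actual value. By (1), the three 2-forms always span a 3-plane on which the wedge product is positive. The group $GL^+(4)$ acts transitively on such planes. So continuous changes of the two coframes keep the form in the shape $\lambda B_{123}-\sum B_i\wedge\omega_i$ with $\lambda>0$. ∎

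**The flat pair.** Write $b=u\hat b$ and $x=r\hat x$, with $\hat b=q_1i\bar q_1$ and $\hat x=q_1\bar q_2$. Then
$$\sigma=4p,\qquad db_{123}=d\big(\tfrac43u^3p\big),\qquad \sum b_i\omega_i=ur\,dr\wedge\theta+ur^2(\kappa-m).$$
For any function $h$ we have $h\,o\equiv\frac12dh\wedge\theta$ modulo exact forms. It follows that $\varphi_\flat=\varphi(f_0,g_0)$, where
$$y=ur^2,\qquad s=r^2-u^2,\qquad g_0=u,\qquad F_0=y-f_0=\tfrac23u^3.$$
Differentiating $y=u(s+u^2)$ gives
$$\partial_yg_0=\frac1{s+3u^2},\qquad \partial_yF_0=\frac{2u^2}{s+3u^2}\in(0,1),\qquad \partial_sF_0=-u\,\partial_yF_0. \tag{3}$$
Hence $(f_0,g_0)$ is admissible.

### 3.2 Completion along $y=0$

We define four types of pair near an interval of the line $y=0$.

* **Type $C_+$:** $g=y\gamma$ and $f=c+y-y^3\mu$, where $c$ is constant and $\gamma,\mu$ are positive smooth functions of $(y^2,s)$.
* **Type $A_+$:** $f,g$ are smooth up to $y=0$, and there $g>0$, $g_y>0$, $f_y=0$, $f_s=g$.
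* **Types $C_-,A_-$:** the pair $(-f,g)$ has type $C_+$, respectively $A_+$.

Each type is admissible for small $y>0$. For $C_+$ we have $F_y(2-F_y)\sim6\mu y^2$ and $F_s^2/g^2=O(y^4)$. For $A_+$ we have $f_y^2+f_s^2/g^2=1-2yg_y/g+O(y^2)$.

The flat pair has type $A_+$ for $s<0$, where $x=0$, and type $C_+$ for $s>0$, where $b=0$.

**Lemma 4.** *For type $C_+$, the form extends smoothly and definitely over $b'=0$ in the chart $(b',\hat x,s)\in\mathbb R^3\times S^3\times\mathbb R$, where $b'=y\hat b$. For type $A_+$, it does so over $x'=0$ in the chart $(\hat b,x',s)\in S^2\times\mathbb R^4\times\mathbb R$, where $x'=\sqrt y\,\hat x$.*

*Proof.* For the flat pair these are smooth charts of $\mathbb R^7$, since $b'=|x|^2b$ and $x'=|b|^{1/2}x$.

For type $C_+$, the potential modulo closed forms is
$$-y(\kappa-m)+\mu y^3\kappa-\tfrac12\gamma\,ds\wedge y\theta .$$
The forms $y(\kappa-m)$ and $y\theta$ are linear in $b'$, with coefficients smooth forms on $S^3$. The form $y^3p=\frac14\iota_{b'}db'_{123}$ is smooth. So is $y^3p'$, which is the same expression in $\hat x^{-1}b'\hat x$. The value of the 3-form at $b'=0$ depends only on the values of $\gamma$ and $\mu$ there. The flat pair has $(\gamma,\mu)=(s^{-1},\frac23s^{-3})$, and after rescaling $ds$ these give all pairs of positive numbers. So the value is definite.

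For type $A_+$, the potential modulo exact forms is
$$ym-2fp+\tfrac12(df-g\,ds)\wedge\theta .$$
The forms $y\theta=\langle\hat b,dx'\,\bar x'\rangle$ and $ym=2yp+\frac12\langle d\hat b\wedge dx'\,\bar x'\rangle$ are smooth, and $df-g\,ds$ is divisible by $y$. So the potential is smooth. At $x'=0$ the 3-form equals
$$d(ym)-2g\,ds\wedge p+\tfrac12g_y\,ds\wedge d(y\theta).$$
The flat pair has $(g,g_y)=(u,\frac12u^{-2})$ there. After rescaling $ds$, these again give all positive pairs. ∎

Consider the involutions
$$S_1(q_1,q_2,y,s)=(q_2,q_1,y,-s),\qquad S_2(q_1,q_2,y,s)=(q_1k,q_2j,y,-s).$$
They send $(m,\kappa,\theta)$ to $(m,\kappa,-\theta)$ and $(m,-\kappa,-\theta)$ respectively. So they transform $(f,g)$ into $(f,g)(y,-s)$ and $(-f,g)(y,-s)$. Thus $S_1$ exchanges $A_\pm$ and preserves $C_\pm$, while $S_2$ exchanges $C_\pm$ and preserves $A_\pm$. We use them to define the completions of types $A_-$ and $C_-$.

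In the $C_+$ chart, $S_1$ acts by $(b',\hat x)\mapsto(\hat x^{-1}b'\hat x,\hat x^{-1})$. In the $A_+$ chart, $S_2$ acts by $(\hat b,x')\mapsto(-\hat b,\hat bx')$. The two involutions commute up to $\hat x\mapsto-\hat x$. Hence both are smooth between all four completions.

### 3.3 A chain of spheres

Near the origin, the flat pair is a smooth transition $A_+|C_+$, read in the direction of increasing $s$. Applying $S_1$, $S_1S_2$ and $S_2$ gives smooth transitions $C_+|A_-$, $A_-|C_-$ and $C_-|A_+$. Each is a copy of flat $\mathbb R^7$. We may also translate $s$ and add constants to $f$.

Place these four transitions at four points of $(2,3)$, so that the types along $\{0\}\times[2,3]$ are
$$C_+,\ A_-,\ C_-,\ A_+,\ C_+ .$$
Choose the values of $f(0,s)$ on the three $C$-intervals to be $2K$, $-\frac1{20}$ and $0$.

Join the transitions as follows. On a $C$-interval, interpolate $\gamma$ and $\mu$. On an $A_\pm$-interval, write $f=c\pm\int g(0,s)\,ds+y^2w$, and interpolate $g$ and $w$, keeping $g,g_y>0$ at $y=0$. If the flat transitions are used on short enough intervals, $\int g(0,s)\,ds$ can be given any positive value. Take $2K+\frac1{20}$ on $A_-$ and $\frac1{20}$ on $A_+$.

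Now stretch $s$ by the factor $R^2$, treating $g\,ds$ as a 1-form. On the two outer $C_+$-intervals, interpolate $\gamma,\mu$ to their flat values. We obtain a pair $(f_1,g_1)$ near the whole line $y=0$, admissible for small $y>0$. It equals $(f_0+2K,g_0)$ for $s\le2R^2$ and $(f_0,g_0)$ for $s\ge3R^2$. Moreover $g_1(0,s)\le CR^{-2}$ for $s>0$. Here and in §3.4, $C$ is independent of $R$.

Let $P^\circ$ be the resulting completion of $Y\times(0,\infty)\times\mathbb R$. It contains
$$\mathbb R^7\setminus\{b=0,\ 2R^2\le|x|^2\le3R^2\}$$
with compact complement. So $P^\circ=\mathbb R^7\#P'$ for a closed manifold $P'$.

The manifold $P^\circ$ deformation retracts onto $\{y=0\}$. This set is a chain $\mathbb R^3,S^4,S^3,S^4,S^3,\mathbb R^4$ in which consecutive members meet in a point. Thus $P'$ is 2-connected and $H^4(P')=\mathbb Z^2$. By the formula for $S_1$, the normal bundle of each $S^4$ is clutched by the double cover $S^3\to SO(3)$, so it has $p_1=\pm4$. Likewise $H^4(E)=\mathbb Z$ and $p_1(E)=\pm4$. By (H3), $P'\cong P$.

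### 3.4 Proof of Proposition 2

It remains to extend the structure outwards. Put $F_1=y-f_1$. Choose $y_0\in(0,1)$ so small that:

* $(f_1,g_1)$ is admissible for $0<y\le2y_0$;
* $g_0,g_1\le CR^{-2}$ on $[0,2y_0]\times[R^2,4R^2]$;
* the function $H(s)=F_1(y_0,s)-F_0(y_0,s)$ satisfies $-2K-1\le H\le\frac1{10}$.

Then $H=-2K$ for $s\le2R^2$, and $H=0$ for $s\ge3R^2$. Admissibility implies $|F_s|<g$, so $|H'|\le CR^{-2}$.

Let $\chi_1(s)$ be a fixed cutoff function of $s/R^2$, equal to 1 on $[2,3]$ and supported in $(\frac32,\frac72)$. Choose $g$ with $g_y>0$ such that:

* $g=g_0$ where $u\ge1$ or $s\notin[R^2,4R^2]$;
* $g=g_1$ near $y=0$, and $g\ge g_1$ for $y\le y_0$;
* for $y\ge y_0$ we have $g\ge g_0$, and also $g\ge\frac14$ on $\operatorname{supp}\chi_1$.

To obtain $g$, let it rise steeply past $\frac14$ before $y=y_0$ and rejoin $g_0$ before $u=1$. Then interpolate with $g_0$ by a cutoff in $s$.

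Fix a smooth $\zeta$ on $[0,\infty)$ with $\zeta(v)=v$ for $v\le\frac14$ and $\zeta=0$ for $v\ge\frac12$. Fix $c>0$ with $c(1+\max|\zeta'|)\le\frac1{2000}$. Set $F=F_1$ for $y\le y_0$, and
$$F=F_0+H+c\,\chi_1^2\,\zeta\big((y-y_0)/R^2\big)\qquad\text{for }y\ge y_0 .$$

We check (2) on $\{u\le3\}$. Increasing $g$ preserves (2), so only points with $y\ge y_0$ and $s\in\operatorname{supp}\chi_1$ need attention. There $R^2\le s+3u^2\le5R^2$. Where $\zeta'\ne1$ we have $u\ge\frac1{20}$, hence $\partial_yF_0\ge10^{-3}R^{-2}$. By (3),
$$\tfrac12\partial_yF_0+c\chi_1^2R^{-2}\le F_y\le1,\qquad |F_s|\le3\,\partial_yF_0+C\chi_1R^{-2}.$$
Since $\partial_yF_0\le CR^{-2}$, for large $R$ we get
$$F_s^2\le CR^{-2}F_y<\tfrac1{16}F_y\le g^2F_y(2-F_y).$$

The function $F$ is continuous across $y=y_0$, so Lemma 1 smooths the form there. We now have a closed $G_2$-structure on the part $\{u\le3\}$ of $P^\circ$. For $u\ge1$ it equals $\varphi_\flat+d(H\kappa)$.

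Put $\hat H=-2K\chi(x/R)$. Then $\hat H-H\ge-\frac1{10}$, because $H=-2K$ on $\operatorname{supp}\hat H$. Define
$$\eta_1=2Hp-\tfrac12dH\wedge\theta,\qquad \eta_2=2\hat Hp=-K\chi(x/R)\sigma .$$
Both forms are smooth for $b\neq0$, and $d\eta_1=d(H\kappa)$. Take $\psi(u)$ equal to 0 for $u\le1$ and to 1 for $u\ge2$, with $0\le\psi'\le2$. On $\{u\ge1\}$ use the form
$$\varphi_\flat+d\big((1-\psi)\eta_1+\psi\eta_2\big)=\varphi_\flat+\frac{\psi'\,(\hat H-H)}{2u^2}\,db_{123}+O(R^{-1}).$$
The error estimate holds because $|d\hat H|\le C/R$ and, for $1\le u\le2$, we have $|dH|\le C/R$ with $\kappa,\theta$ bounded on $\operatorname{supp}dH$. The coefficient of $db_{123}$ lies in $[-\frac1{10},C]$. So the form is positive for large $R$, and it has the required value outside $D$. ∎

## 4. A backward step

Call a closed 3-form on an oriented 7-manifold $W$ *stably positive* if it is positive outside finitely many disjoint interior balls, and this restriction extends to a closed $G_2$-structure on the manifold obtained by summing a copy of $P$ at each ball.

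Write $b=(z,t)$ with $z\in\mathbb R^2$, and put $v=(z,x)\in\mathbb R^6$. Then $\varphi_\flat=\rho_\flat+dt\wedge\omega_\flat$, where $(\rho_\flat,\omega_\flat)$ is the standard $SU(3)$-structure. The form $dz_{12}=dz_1\wedge dz_2$ is the Kähler form of a complex coordinate line. Let $B_L\subset\mathbb R^6$ be the ball of radius $L$. Fix a smooth $a:\mathbb R^6\to[0,1]$, supported in $B_2$ and equal to 1 on $B_1$.

**Proposition 5.** *For each $A>0$ there is $\vartheta>0$ with the following property. For every sufficiently large $L$, there is a 2-form $\gamma$ on $\mathbb R^6\times\mathbb R$ such that:*

1. *$\gamma=0$ for $t\le-9$ and for $|v|\ge3L$;*
2. *$\gamma=-A\,a(v/L)\,dz_{12}$ for $t\ge9$;*
3. *$\varphi+d\gamma$ is stably positive whenever $\varphi$ is closed on $B_{4L}\times[-10,10]$ and $|\varphi-\varphi_\flat|<\vartheta$.*

It is essential that $\vartheta$ does not depend on $L$.

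*Proof.* Take $\chi$ as in Proposition 2, with $\chi=1$ on $\{|x|\le\frac12\}$. Assign the cosets of $9\mathbb Z^4$ in $\frac12\mathbb Z^4$ periodically and surjectively to the points of $11\mathbb Z^2$. This gives a periodic set of points $(z_j,\xi_j)\in\mathbb R^2\times\mathbb R^4$. The sets $\{|z-z_j|\le5,\ |\xi-\xi_j|\le4\}$ are disjoint. For some $\ell$, the sets $\{|z-z_j|\le\ell,\ |\xi-\xi_j|\le\frac12\}$ cover $\mathbb R^6$.

Choose a nonnegative $k\in C_c^\infty(\mathbb R^2)$ with $\int k=4\pi$ and $k\ge k_0>0$ on $\{|z|\le\ell\}$. There is a closed 2-form $\tilde\sigma$ on $\mathbb R^3\setminus0$ such that:

* $\tilde\sigma=\sigma$ for $|b|\le4$;
* $\tilde\sigma=k\,dz_{12}$ for $t\ge7$;
* $\tilde\sigma$ is supported in $\{|z|<5,\ t>-5\}\cup\{|z|<\ell',\ t>5\}$ for some $\ell'$.

Indeed, cut off the two prescribed forms and add them. Their fluxes agree, so the differential of the sum is a compactly supported 3-form of integral zero in the connected region between them. Subtract a compactly supported primitive. Finally, cut $\tilde\sigma$ off inside $\{|b|<1\}$ to make it smooth.

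Put $K=A/k_0$ and
$$\gamma_1=-K\sum_j\chi(x/R-\xi_j)\,\tilde\sigma(z-z_j,t),$$
summing over those $j$ with $|(z_j,R\xi_j)|\le2L+\ell+R$. For $t\ge7$ we have $\gamma_1=-h(v)\,dz_{12}$, where $h\ge0$ everywhere and $h\ge A$ on $B_{2L}$. Let $\psi(t)$ increase from 0 to 1 on $[7,9]$, and set
$$\gamma=\gamma_1+\psi(t)\big(h-A\,a(v/L)\big)\,dz_{12}.$$
Properties 1 and 2 hold when $L$ is large compared with $R$.

Let $D_j$ be the translate of $D$ centred at $b=(z_j,0)$, $x=R\xi_j$. Outside $\bigcup D_j$,
$$d\gamma=\lambda\,db_{123}+O(R^{-1}),\qquad \lambda=\psi'\,(h-Aa(v/L))\in[0,C].$$
The constants are independent of $R$ and of $L\ge R$, because the summands have bounded overlap. Fix $R$ large, so that Proposition 2 also applies. Then, outside $\bigcup D_j$, the form $\varphi_\flat+d\gamma$ takes values in a compact set of positive forms that is independent of $L$.

The translates $D_j'$ of $\{|b|\le4,\ |x|\le4R\}$ are disjoint, and only the $j$th summand is nonzero on $D_j'$. On this convex set, write $\varphi=\varphi_\flat+d\alpha_j$ with $|\alpha_j|\le C_R\vartheta$. Cut $\alpha_j$ off so that it vanishes near $D_j$ and is unchanged outside a smooth ball in the interior of $D_j'$. For small $\vartheta$, positivity outside $\bigcup D_j$ is preserved. Proposition 2 now fills in each $D_j$. ∎

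## 5. Proof of Theorem A and Corollary B

Let $N$ be a closed oriented 6-manifold. For closed definite forms on $N$, write $\rho\prec\rho'$ if some stably positive form on $N\times[0,1]$ has boundary values $\rho$ and $\rho'$. By Lemma 1, this relation is transitive.

**Proposition 6.** *$\rho\prec\rho$ for every closed definite form $\rho$.*

*Proof.* Complete $\rho$ to an $SU(3)$-structure $(\rho,\omega)$. For small $L\varepsilon$, take a maximal $L\varepsilon$-separated set $\{p_i\}\subset N$. The balls $B(p_i,L\varepsilon)$ cover $N$. We can colour the points with a universal number $n_0$ of colours so that balls $B(p_i,4L\varepsilon)$ of one colour are disjoint.

Put $n=3n_0$ and $A=20n+1$, and take $\vartheta$ from Proposition 5. We first choose $L$ large and then $\varepsilon$ small. Below, $o(1)$ refers to $\varepsilon\to0$.

Start with the closed form $\rho+d(t\omega)$ on $N\times[0,20n\varepsilon]$. Divide the interval into $n$ layers of thickness $20\varepsilon$, three for each colour. At each $p_i$ choose an $SU(3)$-frame. In the three layers of its colour, use normal coordinates for the three cyclic permutations of this complex frame. In each of these charts, insert the form $\gamma$ of Proposition 5, scaling lengths by $\varepsilon$ and 3-forms by $\varepsilon^3$. Continue it independently of $t$ above its layer, and add its differential to our form.

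Above its layer, an inserted 2-form equals $-A\varepsilon\,a_i\,dz_{12}$ in unscaled normal coordinates, where $a_i=a(v/L\varepsilon)$. Its differential has norm at most $CA/L$. So in each chart, the background form, including all contributions from lower layers, is within $CnA/L+o(1)$ of $\varphi_\flat$. This is less than $\vartheta$ for suitable $L$ and $\varepsilon$. Hence the total form is stably positive.

Its boundary values are $\rho$ and $\rho-d\eta$, where $\eta$ is minus the sum of $20n\varepsilon\omega$ and the inserted forms at the top. The three coordinate Kähler forms at $p_i$ sum to $\omega$. Therefore
$$\eta/\varepsilon=h\omega+o(1),\qquad h=A\sum_i a_i-20n\in[1,An_0],\qquad |d\eta|\le CnA/L+o(1).$$
On $N\times[0,\varepsilon]$, the closed form
$$\rho+d\big((t/\varepsilon-1)\eta\big)=\rho+dt\wedge\eta/\varepsilon-(1-t/\varepsilon)\,d\eta$$
is thus as close as we wish to $\rho+h\,dt\wedge\omega$. So it is positive, and $\rho\prec\rho-d\eta\prec\rho$. ∎

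**Proposition 7.** *If $\rho,\rho'$ are cohomologous closed definite forms which are homotopic through definite forms, then $\rho\prec\rho'$.*

*Proof.* Take a form exhibiting $\rho\prec\rho$. Add $d(\psi(t)\alpha)$, where $\psi$ equals 1 at one end of $[0,1]$ and is supported near that end. This shows that $\rho\prec\rho+d\alpha$ and $\rho+d\alpha\prec\rho$ for all $C^1$-small $\alpha$.

By (H2) and Hodge theory, $\rho$ and $\rho'$ are joined by definite forms $\rho+d\alpha_\tau$, with $\alpha_\tau$ continuous in $C^1$. Apply the preceding observation at each $\tau$, and use compactness of $[0,1]$ and transitivity. ∎

*Proof of Theorem A.* In case 1, take $Z=\emptyset$ and let $\varphi^f$ be any positive form. In case 2, let $\varphi^f$ be the positive extension and let $a$ be the class of the closed extension. Choose a closed ball $B\subset M\setminus Z$, and deform $\varphi^f$ to have constant coefficients near $B$.

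By (H1), the complement of the centre of $B$ carries a closed positive form $\varphi'$ in the class $a$, homotopic to $\varphi^f$. Put $N=\partial(Z\sqcup B)$. The pullbacks of $\varphi^f$ and $\varphi'$ to $N$ are closed, definite and homotopic. They are cohomologous, since $H^3(S^6)=0$.

Use $\varphi^f$ on $Z\sqcup B$ and $\varphi'$ outside. Insert between them the collar given by Proposition 7, and smooth by Lemma 1. If we first enlarge $Z$ slightly, the smoothing leaves the original $Z$ untouched. This gives the required structure on $M\#kE$ for some even $k$.

To finish case 1, apply the same argument to $M\#E$ to obtain an odd $k$. Any closed $G_2$-structure can be made flat on a small ball by a cutoff, as in §4. Proposition 2 with $K=0$ then raises $k$ by 2. ∎

*Proof of Corollary B.* (1) Apply Theorem A to the boundary of a regular neighbourhood of a presentation complex in $\mathbb R^8$.

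(2) On a closed simply connected manifold with a torsion-free $G_2$-structure, $c^2\smile[\varphi]\neq0$ for every nonzero $c\in H^2(\,\cdot\,;\mathbb R)$ [J, §10.2]. Here $b_2=1$ and $c^2=0$.

(3) Let $M$ be the double of the given manifold $Z$. The spin structure extends to $M$. A $G_2$-structure is given by a metric and a unit spinor, and the spinor extends because $S^7$ is 6-connected. The class of $\varphi$ extends because $M$ retracts onto $Z$, so $\varphi$ also extends as a closed form. Apply Theorem A(2). ∎

## 6. Proof of Theorem C

From now on, $t$ denotes time and $r$ denotes the radial function of the shrinker. Write $\tau(\varphi)=d^*_\varphi\varphi$, so that the flow is $\partial_t\varphi=d\tau(\varphi)$.

### 6.1 An approximate solution

Let $D_\lambda$ be the time-$2\log\lambda$ flow of $V$. On the end it multiplies $r$ by $\lambda$. Use it to extend the conical coordinates to an open set $U\cong(0,\infty)\times\Sigma$, and put $r=0$ on the compact core $X\setminus U$. The self-similar flow
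$$\varphi_X(t)=|t|^{3/2}D_{|t|^{-1/2}}^*\varphi_X,\qquad t<0,$$
extends smoothly on $U$ to $t=0$, with value $\varphi_C$.

Put $\varrho=(r^2+|t|)^{1/2}$. The dilations $\delta_\lambda(x,t)=(D_\lambda x,\lambda^2t)$ scale $\varrho$ by $\lambda$ and $\varphi_X(t)$ by $\lambda^3$. The set $\{\varrho=1,\ t\le0\}$ is compact. So the flow has uniformly bounded geometry at the scale $\varrho$.

On $U$ we have $\varphi_X(t)=\varphi_C+d\beta_X(t)$, where $\beta_X(t)=-\int_t^0\tau(\varphi_X(t'))\,dt'$. Let $\psi(r)$ be a cutoff equal to 1 for $r\le1$ and to 0 for $r\ge\frac32$. On $Z=\{r\le2\}$, define
$$\bar\varphi(t)=\varphi_X(t)\quad(r\le1),\qquad \bar\varphi(t)=\varphi_C+d(\psi\beta_X(t))\quad(r\ge1).$$
For some $t_0\in(0,\frac12)$, this is positive for $-t_0\le t<0$. It is independent of $t$ near $\partial Z$.

By Corollary B(3), $(Z,\bar\varphi(-t_0))$ embeds in a closed manifold $M$ with a closed $G_2$-structure. Extend $\bar\varphi(t)$ by that fixed structure, and put $r=2$ outside $Z$. Then
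$$\partial_t\bar\varphi=d\tau(\bar\varphi)-d\Xi,\qquad \Xi=\tau(\bar\varphi)-\psi\,\tau(\varphi_X(t)).$$
The error $\Xi$ vanishes for $r\le1$ and is smooth up to $t=0$.

### 6.2 Gauge fixing

We use the Bryant–Xu gauge [BX] at the level of potentials. Let $\eta=\eta_1+\eta_7+\eta_{27}$ be a variation of a closed $G_2$-structure $\varphi$. The variation of $*\varphi$ is $*(\frac43\eta_1+\eta_7-\eta_{27})$ [J, §10.3]. Hence
$$D\tau(\eta)=-d^*\eta+d^*\big(\tfrac73\eta_1+2\eta_7\big)+\nabla\varphi\star\eta,$$
where $\star$ denotes a natural contraction.

Write $\eta_1=h\varphi$ and $\eta_7=*(\alpha\wedge\varphi)$. Then $d^*\eta_1=-\iota_{\nabla h}\varphi+h\tau$ and $d^*\eta_7=-*(d\alpha\wedge\varphi)$. The last form equals $\pm d\alpha$ modulo $\Lambda^2_7=\{\iota_W\varphi\}$. So
$$D\tau(\eta)=-d^*\eta+d\,\xi(\eta)+\iota_{W(\eta)}\varphi+\nabla\varphi\star\eta$$
for natural linear operators $\xi$ and $W$, of orders 0 and 1.

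Take $\xi$, $W$, $d^*$ and all norms with respect to $\bar\varphi(t)$. For a 2-form $\beta$, put $\tilde\varphi=\bar\varphi+d\beta$ and consider
$$\partial_t\beta=\tau(\tilde\varphi)-\tau(\bar\varphi)-\iota_{W(d\beta)}\tilde\varphi-d\big(\xi(d\beta)+d^*\beta\big)+\Xi. \tag{4}$$
A solution satisfies $\partial_t\tilde\varphi=\Delta_{\tilde\varphi}\tilde\varphi-\mathcal L_{W(d\beta)}\tilde\varphi$. Pulling back by the flow of $W(d\beta)$ gives a Laplacian flow.

Equation (4) has the form
$$\mathcal P\beta=\Xi+Q(\beta),\qquad \mathcal P=\partial_t+dd^*+d^*d+\nabla\bar\varphi\star\nabla .$$
Here $Q(\beta)$ is a sum of terms $d\beta\star\nabla d\beta$ and $\nabla\bar\varphi\star d\beta\star d\beta$, with coefficients smooth in $d\beta$ for $|d\beta|$ small.

### 6.3 The linear problem on the shrinker

In this subsection $\mathcal P$ is the operator associated with $\varphi_X(t)$. It satisfies $\mathcal P\delta_\lambda^*=\lambda^2\delta_\lambda^*\mathcal P$. We use standard linear parabolic theory [LSU].

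**Lemma 8.** *There are $\mu\in(1,2)$ and a linear map $\mathcal R_X$ with the following property. If $f$ is a measurable 2-form on $X\times[-1,0)$ with $|f|\le\varrho^{\mu-2}$, then $\beta=\mathcal R_Xf$ solves $\mathcal P\beta=f$ and satisfies $|\beta|\le C(\varrho^\mu+\varrho^4)$.*

*Proof.* **Barriers.** If $\mathcal P\beta=f$, then the Weitzenböck formula and Young's inequality give
$$(\partial_t-\Delta-C_0\varrho^{-2})|\beta|^2\le\varrho^2|f|^2,$$
where $\Delta=\operatorname{tr}\nabla^2$. On $\Omega=\{r\ge A|t|^{1/2}\}$, with $A\ge1$, put $h_k=2r^k+A^2t\,r^{k-2}$ for $0\le k\le8$. Then $r^k\le h_k\le2r^k$, and $|\Delta h_k|\le Cr^{k-2}$ with $C$ independent of $A$. Fix $A$ so large that
$$(\partial_t-\Delta-C_0\varrho^{-2})h_k\ge r^{k-2}\quad\text{on }\Omega .$$
On compact subintervals of $[-1,0)$ the geometry is bounded. So the maximum principle applies to solutions of polynomial growth.

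**The return map.** Let $\mathcal B$ be the space of continuous 2-forms on $X$ with finite norm $\sup(1+r^2)^{-2}|\beta|$, measured at $t=-1$. Given $\beta_0\in\mathcal B$, solve $\mathcal P\beta=0$ on $[-1,-\frac14]$ with initial value $\beta_0$. Set
$$\mathcal T\beta_0=4D_{1/2}^*\beta(-\tfrac14).$$
This defines a bounded operator on $\mathcal B$.

Suppose $\|\beta_0\|\le1$. Comparison with $\frac32h_8+Ch_0$ gives $|\beta|\le2r^4$ for $r$ large, uniformly in $\beta_0$. Hence $|\mathcal T\beta_0|\le r^4/8$ for $r$ large. For a compactly supported cutoff $\chi$, the operator $\chi\mathcal T$ is compact, by interior estimates. So $\mathcal T$ is the sum of a compact operator and an operator of norm at most $\frac18$.

The spectrum of $\mathcal T$ in $\{|z|>\frac18\}$ is therefore discrete. Choose $\mu\in(1,2)$ such that $\mathcal S=2^\mu\mathcal T$ has no spectrum on the unit circle. Let $\Pi_s$ and $\Pi_u$ be its spectral projections for the inside and outside of that circle.

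**Choice of initial data.** For a solution of $\mathcal P\beta=f$, put $\beta_n=2^{n(2+\mu)}D_{2^{-n}}^*\beta(-4^{-n})$. By scaling and Duhamel's formula,
$$\beta_{n+1}=\mathcal S\beta_n+f_n,$$
where $f_n\in\mathcal B$ depends linearly on $f$ and $\|f_n\|\le C$. This recurrence has the bounded solution
$$\beta_n=\sum_{0\le j<n}\mathcal S^{n-1-j}\Pi_sf_j-\sum_{j\ge n}\mathcal S^{n-1-j}\Pi_uf_j .$$
Define $\mathcal R_Xf$ to be the solution with this initial value $\beta_0$.

Boundedness of $(\beta_n)$ gives $|\beta|\le C\varrho^\mu$ on $\{r\le A|t|^{1/2}\}$. On $\Omega$, compare $|\beta|^2$ with $C(h_{2\mu}+h_8)$. This barrier dominates the source $\varrho^2|f|^2$, the lateral boundary values and the initial values. ∎

### 6.4 A parametrix on $M$

Cover $M\times[-t_0,0)$ by parabolic cylinders $\mathcal Q_i$ with bounded overlap, of size comparable to $\varrho_i$, on which $\varrho$ is comparable to $\varrho_i$. Where $\varrho$ is small, use the images of a finite family under the dilations $\delta_{2^{-n}}$. Finitely many further cylinders cover the rest. Choose a subordinate partition of unity $\{\chi_i\}$ with scale-invariant derivative bounds.

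Fix $p>9$ and define Banach spaces $\mathcal Y$ and $\mathcal X$ by the norms
$$\|f\|_{\mathcal Y}=\sup_i\varrho_i^{2-\mu}\Big(\varrho_i^{-9}\int_{\mathcal Q_i}|f|^p\Big)^{1/p},$$
$$\|\beta\|_{\mathcal X}=\|\varrho^{-2}\beta\|_{\mathcal Y}+\|\varrho^{-1}\nabla\beta\|_{\mathcal Y}+\|\nabla^2\beta\|_{\mathcal Y}+\|\partial_t\beta\|_{\mathcal Y}.$$
By parabolic Sobolev embedding, $|\beta|+\varrho|\nabla\beta|\le C\varrho^\mu\|\beta\|_{\mathcal X}$, with a corresponding Hölder bound on $\nabla\beta$. Since $\mu>1$, for small $\beta,\beta'\in\mathcal X$ we obtain
$$\|Q(\beta)-Q(\beta')\|_{\mathcal Y}\le C\big(\|\beta\|_{\mathcal X}+\|\beta'\|_{\mathcal X}\big)\|\beta-\beta'\|_{\mathcal X}. \tag{5}$$

**Lemma 9.** *There is a bounded linear map $\mathcal R:\mathcal Y\to\mathcal X$ with $\mathcal P\mathcal R=I+\mathcal K$, where $\mathcal Kf$ is supported in $\{r\ge\frac12\}$ and $\sup|\mathcal Kf|\le C\|f\|_{\mathcal Y}$.*

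*Proof.* Solve $\mathcal Pv_i=f$ on $\mathcal Q_i$ with zero parabolic boundary data, and put $\mathcal R_0f=\sum\chi_iv_i$. By the $L^p$ estimates, $\mathcal R_0:\mathcal Y\to\mathcal X$ is bounded. We have
$$\mathcal P\mathcal R_0f=f+f',\qquad f'=\sum_i[\mathcal P,\chi_i]v_i .$$
The commutators have order one, so $|f'|\le C\varrho^{\mu-2}\|f\|_{\mathcal Y}$.

Let $f''$ be the restriction of $f'$ to $\{r<1\}$, extended by zero to $X\times[-1,0)$. Let $\chi(r)$ be a cutoff equal to 1 for $r\le\frac12$ and supported in $\{r<1\}$. Set
$$\mathcal Rf=\mathcal R_0f-\chi\,\mathcal R_Xf''.$$
This map is bounded, by Lemma 8 and interior $L^p$ estimates. The error
$$\mathcal Kf=(1-\chi)f'-[\mathcal P,\chi]\mathcal R_Xf''$$
has the stated properties. ∎

### 6.5 Conclusion

Let $\mathbf 1_T$ be the indicator function of $\{t\ge-2T\}$. The forms $\Xi$ and $\mathcal Kf$ are bounded and supported where $\varrho\ge\frac12$. Therefore
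$$\|\mathbf 1_T\Xi\|_{\mathcal Y}\le CT^{1/p},\qquad \|\mathbf 1_T\mathcal Kf\|_{\mathcal Y}\le CT^{1/p}\|f\|_{\mathcal Y}.$$
Together with (5), this shows that for small $T$ the map
$$f\longmapsto\mathbf 1_T\big(\Xi+Q(\mathcal Rf)-\mathcal Kf\big)$$
is a contraction of a small ball in $\mathcal Y$. Let $f$ be its fixed point. Then $\beta=\mathcal Rf$ solves (4) for $t\ge-2T$, and $\tilde\varphi=\bar\varphi+d\beta$ is positive.

Equation (4) is a quasilinear parabolic system. Its leading coefficients depend on $\beta$ only through $d\beta$, which is small and Hölder continuous. Interior Schauder estimates at the scale $\varrho$ show that $\beta$ is smooth for $-T\le t<0$, with
$$|\nabla^j(\tilde\varphi-\bar\varphi)|\le C_j\,\varrho^{\mu-1-j}\qquad(j\ge0).$$
Since $\mu>1$, it follows that
$$|t|^{-3/2}D_{|t|^{1/2}}^*\tilde\varphi(t)\longrightarrow\varphi_X\quad\text{in }C^\infty_{\rm loc}(X).$$

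The same estimates give $|\mathrm{Rm}|\le C\varrho^{-2}\le C|t|^{-1}$. As $X$ is not flat, the convergence gives $\max|\mathrm{Rm}|\ge c|t|^{-1}$, after decreasing $T$. On $\{r>0\}$, all derivatives are locally bounded up to $t=0$. So $\tilde\varphi(t)$ converges smoothly there, and the limit is $\varphi_C+O(r^{\mu-1})$ near $r=0$. Pulling back by the flow of $W(d\beta)$ gives the Laplacian flow of Theorem C. ∎
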